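\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[The Michael--Simon--Serre inequality for surfaces]
{THE SHARP MICHAEL--SIMON--SERRE INEQUALITY \\ FOR SURFACES OF ARBITRARY CODIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serre's determinant inequality, with its sharp planar constant, for
positive semidefinite tensor fields on compact surfaces of any topology immersed
in Euclidean spaces of any dimension. It follows from a sharp bound for the
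weighted area of an arbitrary map from a surface in terms of the total mass of
its weighted Laplacian and boundary flux. The proof reduces the problem to trees
by means of a spanning tree formula for the minors of electric currents. We
deduce Brendle's Sobolev inequality for nonorientable surfaces of any
codimension, a sharp weighted inequality for minimal surfaces in a hemisphere,
and a bound for the number of triple junctions of a geodesic net which does not
depend on the ambient dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Let $X:\Sigma\to\R^n$ be an immersion of a compact surface, with second
fundamental form $\II$ and outward unit conormal $\nu$. A {\em stress} on
$\Sigma$ is a smooth field $S$ of symmetric positive semidefinite endomorphisms
of $T\Sigma$. Its {\em total load} is
\begin{equation}\label{eqLoad}
\mathcal{L}(S)=\int_\Sigma\sqrt{|\dv S|^2+|\langle S,\II\rangle|^2}\,dA
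+\int_{\partial\Sigma}|S\nu|\,ds ,
\end{equation}
where $\langle S,\II\rangle=\sum_i\II(Se_i,e_i)$ for an orthonormal frame
$e_1,e_2$. In mechanical terms, $\mathcal{L}(S)$ is the total magnitude of the
external forces needed to keep the membrane $\Sigma$ in equilibrium under the
tension $S$. We are concerned with the inequality
\begin{equation}\label{eqProblem}
4\pi\int_\Sigma\det S\,dA\;\le\;\mathcal{L}(S)^2 .
\end{equation}

When $\Sigma$ is minimal and $S$ is the identity, \eqref{eqProblem} is the
isoperimetric inequality $4\pi A\le L^2$. Carleman \cite{Ca} proved it for
minimal discs, Li, Schoen and Yau \cite{LSY} for weakly connected boundaries,
and Almgren \cite{Al} for area minimizers. The history is surveyed in \cite{Ch}.
For an {\em isotropic} stress $S=f\,\mathrm{Id}$, inequality \eqref{eqProblem}
is the sharp form of the Michael--Simon Sobolev inequality. Brendle \cite{Br}
proved this for submanifolds of any dimension in codimension at most two, and
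Han and Xu \cite{HX} reached codimension four. Very recently Li, Wu and Zhou
\cite{LWZ} obtained $4\pi A\le L^2$ for all minimal surfaces in $\R^n$. They also
proved the isotropic case of \eqref{eqProblem} in every codimension when
$\Sigma$ is orientable, and a weaker form of it when $\Sigma$ is not.

For general stresses in flat space, \eqref{eqProblem} is the two-dimensional case
of Serre's compensated integrability inequality \cite{Se}. Brendle's method has
been adapted to tensors on submanifolds by D.~Pham and by Y.~Wu, C.~Yi and
Y.~Zheng, but its constant deteriorates as the codimension grows. The argument of
\cite{LWZ} has no such loss. However, it tests the first variation with vector
fields whose derivative is controlled only through its traces on two-planes, and
so it uses isotropy. These works leave open whether \eqref{eqProblem} holds for
all stresses in all codimensions.

We show in Theorem \ref{thmStress} that it does, with no hypothesis on the
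topology of $\Sigma$. The result is deduced from Theorem \ref{thmMap}, which
concerns an arbitrary smooth map $h:\Sigma\to\R^n$ from a Riemannian surface and
an arbitrary weight $c\ge0$. The map need not be conformal or immersed.

Our method uses neither transport nor test vector fields. We replace the surface
by an electrical network with vector valued potentials. The currents at a vertex
form a closed polygon, as in Maxwell's reciprocal diagrams \cite{Mx}, and the
areas of these polygons add up to a discrete version of $\int\det S$. When the
network is a tree, the polygons fit together into a disc and the inequality is
elementary. In general the area bivector of each polygon is the {\em average} of
the bivectors obtained by routing the same loads through the spanning trees of
the network, see Theorem \ref{thmTrees}. The triangle inequality then removes the
topology and the codimension at the same time.

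The argument is strictly two-dimensional, for the reason given in Remark
\ref{remDim}. We do not settle the analogue of \eqref{eqProblem} for
submanifolds of dimension three or more. Nor do we settle the sharp unweighted
isoperimetric inequalities for minimal surfaces of arbitrary topology in spheres
or in Cartan--Hadamard manifolds.

\subsection*{Outline of the paper}
Section \ref{secPre} introduces polygons, networks and polyhedral metrics. The
spanning tree formula is proved in Section \ref{secTrees}, and the isoperimetric
inequality for networks in Section \ref{secIsop}. Section \ref{secMain} contains
the two main theorems. Sections \ref{secAppl} and \ref{secNets} give the
applications to surfaces and to geodesic nets.

\section{Preliminaries and discrete setting}\label{secPre}

\subsection{Closed polygons}
We give $\Lambda^2\R^n$ its usual Euclidean norm, so that
$|a\wedge b|^2=|a|^2|b|^2-\langle a,b\rangle^2$. For a linear map $M$ from a
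Euclidean plane with orthonormal basis $e_1,e_2$ into $\R^n$ we put
$J(M)=|Me_1\wedge Me_2|$. With Hilbert--Schmidt norms,
\begin{equation}\label{eqJcont}
|J(M)-J(M')|\le(|M|+|M'|)\,|M-M'| .
\end{equation}
For a map $h$ from a surface into $\R^n$, the measure $J(dh)\,dA$ does not depend
on the metric of the surface.

\begin{definition}
The {\em area bivector} of a sequence $s_1,\dots,s_k\in\R^n$ is
$$B(s_1,\dots,s_k)=\frac12\sum_{i<j}s_i\wedge s_j .$$
\end{definition}

It does not change if zero vectors are deleted, or if the vector $-\sum s_i$ is
appended. Moreover
\begin{equation}\label{eqSplit}
B(s_1,\dots,s_k)=\tfrac12\,s_1\wedge s_2+B(s_1+s_2,s_3,\dots,s_k).
\end{equation}

The case $k=3$ of the next lemma is the Neuberg--Pedoe inequality \cite{Pe}.

\begin{lemma}\label{lemPolygon}
Let $k\ge2$, let $s_1+\dots+s_k=0$, and let $\theta_1,\dots,\theta_k$ be positive
numbers with sum $\pi$. Then
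$$4\,|B(s_1,\dots,s_k)|\le\sum_{i=1}^k|s_i|^2\cot\theta_i .$$
\end{lemma}

\begin{proof}
For $k=2$ both sides vanish. Let $k\ge3$ and put
$$\gamma=\pi-\theta_1-\theta_2,\quad \rho=\cot\gamma,\quad
p=\cot\theta_1+\rho,\quad q=\cot\theta_2+\rho .$$
Then $p=\sin\theta_2/(\sin\theta_1\sin\gamma)$ and
$q=\sin\theta_1/(\sin\theta_2\sin\gamma)$ are positive, and $pq=1+\rho^2$. The
Cauchy--Schwarz inequality in $\R^2$ gives
$$2|s_1\wedge s_2|-2\rho\langle s_1,s_2\rangle
\le2\sqrt{1+\rho^2}\,|s_1||s_2|\le p|s_1|^2+q|s_2|^2 .$$
Since $\rho=-\cot(\theta_1+\theta_2)$, this reads
$$2|s_1\wedge s_2|\le|s_1|^2\cot\theta_1+|s_2|^2\cot\theta_2
-|s_1+s_2|^2\cot(\theta_1+\theta_2).$$
We add the inductive hypothesis for $s_1+s_2,s_3,\dots,s_k$ with the angles
$\theta_1+\theta_2,\theta_3,\dots,\theta_k$, and use \eqref{eqSplit}.
\end{proof}

\subsection{Networks}
Let $G=(V,E)$ be a finite connected graph with at least two vertices and no
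loops. At each vertex we fix a linear order of the incident edges. These orders
are arbitrary.

\begin{definition}
A {\em flow} $f$ assigns a vector $f_{v,e}\in\R^n$ to each edge $e$ and each of
its endpoints $v$, with $f_{v,e}=-f_{w,e}$ when $e$ joins $v$ and $w$. If
$e_1,\dots,e_k$ are the edges at $v$ in their order, the {\em load} and the
{\em area bivector} of $f$ at $v$ are
$$F_v=-\sum_{i=1}^kf_{v,e_i},\qquad B_v(f)=B(f_{v,e_1},\dots,f_{v,e_k}).$$
\end{definition}

The loads of a flow have sum zero. Conversely, given vectors $F_v$ with sum zero
and a spanning tree $T$ of $G$, there is exactly one flow $f^T$ which has these
loads and vanishes on the edges outside $T$.

\begin{definition}
A {\em network} consists of such a graph, conductances $c_e>0$ and a map
$x:V\to\R^n$. Its {\em current} is the flow $f_{v,e}=c_e(x_w-x_v)$, where $e$
joins $v$ and $w$.
\end{definition}

\subsection{Polyhedral metrics}
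A smooth triangulation of a closed surface $\Sigma$ is a homeomorphism from a
finite simplicial complex onto $\Sigma$ which is a smooth embedding on each
closed simplex. A {\em polyhedral metric} is given by such a triangulation and a
constant Euclidean metric on each triangle, with matching edge lengths. It is
bi-Lipschitz to any smooth metric, so it defines the same space $H^1(\Sigma)$.

\begin{theorem}[\cite{BZ}, \cite{Sa}]\label{thmBZ}
A finite triangulated polyhedral surface has a subdivision into Euclidean
triangles, again forming a triangulation, in which no angle exceeds $\pi/2$.
\end{theorem}

\begin{lemma}\label{lemApprox}
Let $(\Sigma,g)$ be a closed Riemannian surface, $c$ a smooth positive function
and $\eta>0$. There are a polyhedral metric $g'$ whose triangles have no obtuse
angles, and a function $c'$ constant on each triangle, such that
$$(1+\eta)^{-1}g\le g'\le(1+\eta)g,\qquad(1+\eta)^{-1}c\le c'\le(1+\eta)c .$$
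\end{lemma}

\begin{proof}
Take a smooth triangulation and divide each triangle of the complex into $k^2$
congruent ones. Give each small triangle the constant metric in which its edges
have their $g$-lengths. A quadratic form on the plane is determined linearly by
its values on the three edge directions. Hence this metric differs from $g$ by
$O(1/k)$, uniformly, and in particular it is positive definite for large $k$. Let
$c'$ on each small triangle be the value of $c$ at one of its points. Now fix $k$
large and apply Theorem \ref{thmBZ}.
\end{proof}

\section{Averaging over spanning trees}\label{secTrees}

For a spanning tree $T$ of a network we write
$$c(T)=\prod_{e\in T}c_e,\qquad p(T)=\frac{c(T)}{\sum_{T'}c(T')},$$
where the sum runs over all spanning trees. Kirchhoff \cite{Ki} showed that the
current equals $\sum_Tp(T)f^T$. We need the same statement for the $2\times2$
minors of the current. This identity is not new. It belongs with the results of
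\cite{Ma} and \cite{BP}, and is a case of the mean projection theorem for
exterior powers \cite{KL}. We include the short proof.

\begin{theorem}\label{thmTrees}
Let $f$ be the current of a network, and let $f^T$ be the tree flows with the
same loads. Then, for every vertex $v$,
\begin{equation}\label{eqTrees}
B_v(f)=\sum_Tp(T)\,B_v(f^T).
\end{equation}
\end{theorem}

\begin{proof}
It is enough to check each component of the bivectors, so we may assume $n=2$.
Orient the edges, and regard a flow as the $|E|\times2$ matrix whose row $e$ is
its value at the tail of $e$. Fix a vertex $o$, translate so that $x_o=0$, and put
$r=|V|-1$. Let $D$ be the $r\times|E|$ incidence matrix, with entries $+1$ at
heads and $-1$ at tails, and with the row of $o$ deleted. Let $C$ be the diagonal
matrix of conductances. Regard $x$ and $F$ as $r\times2$ matrices. Then
$$f=CD^{t}x,\qquad Kx=F,\qquad\text{where }K=DCD^{t}.$$

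For a set $T$ of $r$ edges, a subscript $T$ will denote the restriction of a
matrix to the columns in $T$. Recall that $\det D_T=\pm1$ if $T$ is a spanning
tree, and $\det D_T=0$ otherwise. In the first case the rows of $f^T$ indexed by
$T$ form the matrix $D_T^{-1}F$. The Cauchy--Binet formula gives
$\det K=\sum_Tc(T)>0$.

Let $P$ be the $2\times|E|$ matrix which selects the rows of two distinct edges.
We have
$$\begin{pmatrix}K&F\\PCD^{t}&0\end{pmatrix}
=\begin{pmatrix}D&F\\P&0\end{pmatrix}
\begin{pmatrix}CD^{t}&0\\0&I_2\end{pmatrix}.$$
By the Schur complement formula, the left side has determinant
$$\det K\cdot\det(-PCD^{t}K^{-1}F)=\det K\cdot\det(Pf).$$
We expand the right side by Cauchy--Binet. A maximal minor of the second factor
vanishes unless its rows are the last two together with the edges of a spanning
tree. So the determinant is also
$$\sum_T\det\begin{pmatrix}D_T&F\\P_T&0\end{pmatrix}c(T)\det D_T
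=\sum_Tc(T)\,(\det D_T)^2\det(-P_TD_T^{-1}F).$$
It follows that $\det(Pf)=\sum_Tp(T)\det(Pf^T)$. Finally, $B_v$ is a linear
combination of such minors, with coefficients that do not depend on the flow.
\end{proof}

\section{Isoperimetric results for networks}\label{secIsop}

\begin{theorem}\label{thmNetwork}
Let $f$ be the current of a network in $\R^n$, with loads $F_v$. For any positive
numbers $\theta_v$ with $\sum_v\theta_v=\pi$ we have
\begin{equation}\label{eqNetA}
4\sum_v|B_v(f)|\le\sum_v|F_v|^2\cot\theta_v .
\end{equation}
In particular
\begin{equation}\label{eqNetB}
4\pi\sum_v|B_v(f)|\le\Big(\sum_v|F_v|\Big)^2 .
\end{equation}
\end{theorem}

\begin{proof}
By Theorem \ref{thmTrees} and the triangle inequality, it suffices to prove
\eqref{eqNetA} for each tree flow $f^T$.

For an edge $e\in T$ with endpoint $v$, let $\theta_{v,e}$ be the sum of the
numbers $\theta_w$ over the component of $T-e$ which does not contain $v$. At a
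given vertex $v$, the positive numbers $\theta_v$ and $\theta_{v,e}$ add up to
$\pi$. The vectors $f^T_{v,e}$ with $e\in T$, taken in their order and followed
by $F_v$, have sum zero and area bivector $B_v(f^T)$. Lemma \ref{lemPolygon}
therefore gives
$$4|B_v(f^T)|\le|F_v|^2\cot\theta_v
+\sum_{e\in T,\;e\ni v}|f^T_{v,e}|^2\cot\theta_{v,e}.$$
If $e$ joins $v$ and $w$, then $\theta_{v,e}+\theta_{w,e}=\pi$ and
$|f^T_{v,e}|=|f^T_{w,e}|$. Thus the edge terms cancel when we sum over $v$, and
\eqref{eqNetA} follows.

Now let $L=\sum_v|F_v|$ and $\varepsilon>0$, and choose
$\theta_v=\pi(|F_v|+\varepsilon)/(L+\varepsilon|V|)$. As $\cot\theta<1/\theta$ on
$(0,\pi)$, the right side of \eqref{eqNetA} is at most
$L(L+\varepsilon|V|)/\pi$. Letting $\varepsilon\to0$ we get \eqref{eqNetB}.
\end{proof}

\begin{remark}
The theorem is false for general flows. Circulations around two cycles through a
vertex can produce a nonzero bivector there with no load at all. Ohm's law enters
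only through Theorem \ref{thmTrees}.
\end{remark}

\section{Main results}\label{secMain}

In this section and the next, $\Sigma$ is a compact surface with smooth, possibly
empty, boundary. It need not be connected or orientable, and $n\ge2$ is
arbitrary. Differential operators act on vector valued maps componentwise.

\begin{theorem}\label{thmMap}
Let $g$ be a Riemannian metric on $\Sigma$, let $c\ge0$ be a smooth function, and
let $h:\Sigma\to\R^n$ be a smooth map. Then
\begin{equation}\label{eqMap}
4\pi\int_\Sigma c^2J(dh)\,dA\le
\Big(\int_\Sigma|\dv(c\nabla h)|\,dA
+\int_{\partial\Sigma}c\,|\partial_\nu h|\,ds\Big)^2 .
\end{equation}
\end{theorem}

We use the following polyhedral version, whose proof comes after that of the
theorem.

\begin{proposition}\label{propPoly}
Let $\Sigma$ be closed and connected, with a polyhedral metric whose triangles
have no obtuse angles. Let $c>0$ be constant on each triangle. Suppose that
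$u\in H^1(\Sigma,\R^n)$ and $F\in L^2(\Sigma,\R^n)$ satisfy
$-\dv(c\nabla u)=F$ weakly. Then
$$4\pi\int_\Sigma c^2J(du)\,dA\le\Big(\int_\Sigma|F|\,dA\Big)^2 .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmMap}]
The inequalities for the components of $\Sigma$ imply the one for $\Sigma$, so we
assume that $\Sigma$ is connected.

Suppose first that $\Sigma$ is closed and $c>0$. Put $F=-\dv(c\nabla h)$, so that
$\int_\Sigma F\,dA=0$. For $0<\eta<1$ take $g'$ and $c'$ from Lemma
\ref{lemApprox}, and consider the two energy forms
$$\mathcal{E}(\phi,\psi)=\int_\Sigma c\,\langle d\phi,d\psi\rangle_g\,dA,\qquad
\mathcal{E}'(\phi,\psi)=\int_\Sigma c'\langle d\phi,d\psi\rangle_{g'}\,dA' .$$
They satisfy
$|\mathcal{E}(\phi,\psi)-\mathcal{E}'(\phi,\psi)|
\le C\eta\|d\phi\|_2\|d\psi\|_2$, with $C$ independent of $\eta$. By the
Lax--Milgram theorem there is $u\in H^1(\Sigma,\R^n)$ with
$$\mathcal{E}'(u,\psi)=\int_\Sigma\langle F,\psi\rangle\,dA=\mathcal{E}(h,\psi)
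\qquad\text{for all }\psi\in H^1(\Sigma,\R^n).$$
Taking $\psi=u-h$ we find
$$\mathcal{E}'(u-h,u-h)=\mathcal{E}(h,u-h)-\mathcal{E}'(h,u-h),$$
and hence $\|du-dh\|_2=O(\eta)$. Proposition \ref{propPoly}, applied with the
right hand side $F\,dA/dA'$, gives
$$4\pi\int_\Sigma(c')^2J(du)\,dA\le\Big(\int_\Sigma|F|\,dA\Big)^2 .$$
Here we have used that $J(du)\,dA$ is the same for both metrics. We let
$\eta\to0$ and use \eqref{eqJcont}. This proves \eqref{eqMap} on closed surfaces
for $c>0$. It follows for $c\ge0$ by considering $c+\delta$ and letting
$\delta\to0$.

If $\partial\Sigma\neq\emptyset$, we embed $\Sigma$ in its double and extend $g$
and $h$ smoothly. Let $\chi$ be a smooth nondecreasing function which is $0$ on
$(-\infty,1/2]$ and $1$ on $[1,\infty)$. Put
$\chi_\varepsilon=\chi(\operatorname{dist}(\cdot,\partial\Sigma)/\varepsilon)$ on
$\Sigma$. For small $\varepsilon$ the weight $\chi_\varepsilon c$ extends by zero
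to a smooth function on the double, so
$$4\pi\int_\Sigma\chi_\varepsilon^2c^2J(dh)\,dA\le
\Big(\int_\Sigma\chi_\varepsilon|\dv(c\nabla h)|\,dA
+\int_\Sigma c\,|dh(\nabla\chi_\varepsilon)|\,dA\Big)^2 .$$
By the co-area formula the last integral tends to
$\int_{\partial\Sigma}c\,|\partial_\nu h|\,ds$ as $\varepsilon\to0$. This gives
\eqref{eqMap}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propPoly}]
Divide each triangle into $k^2$ congruent triangles similar to it. Among the
continuous maps which are affine on each small triangle, let $u_k$ minimize
$\int_\Sigma c\,|du_k-du|^2\,dA$. Smooth maps are dense in $H^1$, and their
piecewise affine interpolants converge to them in $H^1$. Therefore
\begin{equation}\label{eqConv}
du_k\longrightarrow du\quad\text{in }L^2 .
\end{equation}

Let $\phi_v$ be the piecewise affine function equal to $1$ at the vertex $v$ and
to $0$ at the others. By minimality $u_k$ satisfies the weak equation when it is
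tested with $\phi_v$. The classical cotangent formula, see \cite{PP}, turns this
into
$$\sum_{w\sim v}c_{vw}\big(u_k(v)-u_k(w)\big)=\int_\Sigma\phi_vF\,dA,
\qquad c_{vw}=\tfrac12\,(c_+\cot\beta_++c_-\cot\beta_-).$$
Here $\beta_\pm$ are the angles opposite the edge $vw$ in the two adjacent
triangles, and $c_\pm$ are the values of $c$ on them. No angle is obtuse, so
$c_{vw}\ge0$. Each triangle has at least two acute angles, so the graph stays
connected when we discard the edges with $c_{vw}=0$. We obtain a network with
$x_v=u_k(v)$ and loads $F_v=\int_\Sigma\phi_vF\,dA$. Write $B_v^k$ for the area
bivectors of its current. Since $\phi_v\ge0$ and $\sum_v\phi_v=1$, inequality
\eqref{eqNetB} yields
\begin{equation}\label{eqDiscrete}
4\pi\sum_v|B^k_v|\le\Big(\int_\Sigma|F|\,dA\Big)^2
\end{equation}
for any choice of the orders at the vertices.

Fix one of the original triangles $\Delta$. Let $a_1,a_2,a_3$ be its edge vectors,
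with $a_1+a_2+a_3=0$, and let $\alpha_1,\alpha_2,\alpha_3$ be the opposite angles.
Let $V_k$ be the set of vertices in the interior of $\Delta$. A vertex $v\in V_k$
has the six neighbours $v\pm a_i/k$, with conductances $c\cot\alpha_i$. We order
its edges according to the directions
$$a_1,\ -a_3,\ a_2,\ -a_1,\ a_3,\ -a_2 .$$
A discarded edge carries the zero vector and does not affect $B^k_v$.

Suppose for a moment that $du_k$ equals one linear map $M$ on all six triangles
at $v$. We have
$$B(p,q,r,-p,-q,-r)=p\wedge q+p\wedge r+q\wedge r,$$
$$a_1\wedge a_2=a_2\wedge a_3=a_3\wedge a_1,\qquad
\sum_{i<j}\cot\alpha_i\cot\alpha_j=1 .$$
Hence $B^k_v=c^2k^{-2}Ma_1\wedge Ma_2$. Its norm is $2|\Delta|k^{-2}c^2J(M)$,
where $|\Delta|$ is the area of $\Delta$.

In general, let $M$ be any continuous field of linear maps on $\Delta$. For
$v\in V_k$ let $\delta_v$ be the largest value of $|du_k-M(v)|$ on the six
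triangles at $v$. Below, $C$ denotes constants depending only on $\Delta$ and $c$.
Each current at $v$ differs by at most $C\delta_v/k$ from its value for the linear
map $M(v)$. As $B$ is quadratic,
\begin{equation}\label{eqLocal}
|B^k_v|\ge\frac{2|\Delta|}{k^2}\,c^2J(M(v))
-\frac{C}{k^2}\,\delta_v\big(|M(v)|+\delta_v\big).
\end{equation}
The set $V_k$ is the part of a lattice of covolume $2|\Delta|/k^2$ which lies in
the interior of $\Delta$. Thus
$2|\Delta|k^{-2}\sum_{V_k}\varphi(v)\to\int_\Delta\varphi\,dA$ for every
continuous $\varphi$. Each small triangle has area $|\Delta|/k^2$ and three
vertices, and $M$ is uniformly continuous. So \eqref{eqConv} gives
$$\limsup_{k\to\infty}\frac1{k^2}\sum_{v\in V_k}\delta_v^2\le C\,\|du-M\|^2,$$
where the norm is that of $L^2(\Delta)$. Summing \eqref{eqLocal} and applying the
Cauchy--Schwarz inequality, we get
$$\liminf_{k\to\infty}\sum_{v\in V_k}|B^k_v|\ge\int_\Delta c^2J(M)\,dA
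-C\,\|du-M\|\big(\|M\|+\|du-M\|\big).$$
Now let $M\to du$ in $L^2(\Delta)$. By \eqref{eqJcont} the right side tends to
$\int_\Delta c^2J(du)\,dA$. We add these inequalities over the finitely many
triangles $\Delta$ and compare with \eqref{eqDiscrete}.
\end{proof}

A positive definite stress amounts to a weight together with a conformal
structure, which in general differs from the induced one. This is why we need
Theorem \ref{thmMap} for maps which are not conformal.

\begin{theorem}\label{thmStress}
Let $X:\Sigma\to\R^n$ be a smooth immersion and let $S$ be a stress on $\Sigma$.
Then
$$4\pi\int_\Sigma\det S\,dA\le
\Big(\int_\Sigma\sqrt{|\dv S|^2+|\langle S,\II\rangle|^2}\,dA
+\int_{\partial\Sigma}|S\nu|\,ds\Big)^2 .$$
The constant $4\pi$ is optimal for every $n\ge2$.
\end{theorem}

\begin{proof}
Replacing $S$ by $S+\varepsilon\,\mathrm{Id}$ and letting $\varepsilon\to0$, we
may assume that $S$ is positive definite. Let $g$ be the induced metric, and put
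$$c=\sqrt{\det S},\qquad\tilde g=g(cS^{-1}\cdot\,,\cdot).$$
Since $\det(cS^{-1})=1$, the metrics $g$ and $\tilde g$ have the same area
element. Consequently a vector field has the same divergence, and the same flux
element along $\partial\Sigma$, in both metrics. Moreover
$c\,\tilde\nabla\phi=S\nabla\phi$ for every function $\phi$. Taking for $\phi$ the
components of $X$, whose Hessians are the components of $\II$, we obtain
$$\widetilde{\dv}(c\,\tilde\nabla X)=dX(\dv S)+\langle S,\II\rangle,\qquad
c\,\partial_{\tilde\nu}X\,d\tilde s=dX(S\nu)\,ds .$$
In the first formula the first summand is tangent and the second is normal.
Finally $c^2J(dX)\,dA=\det S\,dA$. The inequality is now Theorem \ref{thmMap} for
$\tilde g$, $c$ and $h=X$. Equality holds for a round planar disc with
$S=\mathrm{Id}$.
\end{proof}

\begin{remark}
As observed by Serre \cite{Se}, there are many anisotropic cases of equality. Let
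$\varphi$ be a smooth convex function whose gradient maps a compact planar domain
diffeomorphically onto the unit disc, and let $S$ be the cofactor matrix of
$D^2\varphi$. Then $\dv S=0$, $\int\det S=\pi$ and $\int|S\nu|=2\pi$.
\end{remark}

\begin{remark}\label{remDim}
On an $m$-dimensional submanifold the quantity to be bounded is
$\int(\det S)^{1/(m-1)}$. Theorem \ref{thmTrees} has an analogue for $m\times m$
minors. But the power $1/(m-1)$ is convex only for $m=2$, so the reduction to
trees breaks down when $m\ge3$.
\end{remark}

\section{Applications to surfaces}\label{secAppl}

The choice $S=f\,\mathrm{Id}$ in Theorem \ref{thmStress} gives Brendle's
inequality. For orientable surfaces it is contained in \cite[Theorem 1.3]{LWZ},
and here that hypothesis is removed. We write $H$ for the trace of $\II$.

\begin{corollary}
For every compact surface $\Sigma$ immersed in $\R^n$ and every smooth $f\ge0$,
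$$2\sqrt{\pi}\,\Big(\int_\Sigma f^2\,dA\Big)^{1/2}\le
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}\,dA+\int_{\partial\Sigma}f\,ds .$$
\end{corollary}

The next application uses a map which is not conformal, namely the central
projection of a hemisphere.

\begin{corollary}\label{corSphere}
Let $X:\Sigma\to\mathbb{S}^n$ be a minimal immersion into the open unit hemisphere
centred at $o$. Put $w=\langle X,o\rangle=\cos r$, where $r$ is the distance to
$o$, and let $L$ be the length of $\partial\Sigma$. Then
$$4\pi\int_\Sigma w\sqrt{w^2+|\nabla w|^2}\,dA\le
\Big(\int_{\partial\Sigma}\sqrt{w^2+(\partial_\nu w)^2}\,ds\Big)^2\le L^2 .$$
Both inequalities are equalities for totally geodesic round discs centred at $o$.
\end{corollary}

\begin{proof}
Take $h=X/w:\Sigma\to\R^{n+1}$ and $c=w^2$, so that $c\,dh=w\,dX-X\,dw$. Since
$\Delta X=-2X$ and $\Delta w=-2w$, we have $\dv(c\nabla h)=0$. Since $X$ is a unit
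vector orthogonal to the image of $dX$, the Gram form of $c\,dh$ is
$w^2g+dw\otimes dw$. Therefore
$$c^2J(dh)=w\sqrt{w^2+|\nabla w|^2},\qquad
c\,|\partial_\nu h|=\sqrt{w^2+(\partial_\nu w)^2},$$
and Theorem \ref{thmMap} gives the first inequality. The second follows from
$w^2+|\nabla w|^2\le1$. On a totally geodesic disc of radius $R$ centred at $o$ we
have $w^2+|\nabla w|^2=1$, and all three terms equal $4\pi^2\sin^2R$.
\end{proof}

\begin{remark}
Choe and Gulliver \cite{CG} bound the larger quantity $4\pi\int_\Sigma\cos r\,dA$
by $L^2$ under connectivity hypotheses on the boundary. Corollary \ref{corSphere}
needs no such hypothesis, at the price of the factor $\sqrt{w^2+|\nabla w|^2}$.
\end{remark}

\section{Geodesic nets with triple junctions}\label{secNets}

By a {\em trivalent geodesic net} we mean a finite connected graph in $\R^n$ with
straight edges, in which each vertex is either an {\em endpoint}, of degree one,
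or a {\em junction}, where three edges meet at angles of $2\pi/3$. Gromov asked
for bounds on the number of vertices of a geodesic net in terms of the number of
its endpoints. Memarian \cite{Me} found the optimal bound for trivalent nets in
the plane. The following bound holds in all dimensions.

\begin{corollary}\label{corNets}
A trivalent geodesic net in $\R^n$ with $k\ge2$ endpoints has at most
$$\frac{k}{\sqrt3}\,\cot\frac{\pi}{k}$$
junctions.
\end{corollary}

\begin{proof}
Give each edge the inverse of its length as conductance, so that all currents are
unit vectors. At a junction $F_v=0$ and $|B_v|=\sqrt3/4$. At an endpoint $|F_v|=1$
and $B_v=0$. We apply \eqref{eqNetA}, and let $\theta_v$ tend to $0$ at the
junctions and to $\pi/k$ at the endpoints.
\end{proof}

\begin{remark}
The number of junctions has the same parity as $k$. For $k=3,4,\dots,10$,
Corollary \ref{corNets} thus allows at most $1,2,3,6,7,10,13,16$ junctions. These
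values are attained by pieces of the planar honeycomb, so they are the exact
maxima in every dimension. The hexagonal pieces of the honeycomb have $6j$
endpoints and $6j^2$ junctions. Hence for large $k$ the bound is optimal up to the
factor $2\sqrt3/\pi<1.11$. We do not know whether the planar maximum is the
maximum in $\R^n$ for every $k$.
\end{remark}

\begin{thebibliography}{LWZ}

\bibitem[Al]{Al} F. Almgren, {\em Optimal isoperimetric inequalities},
Indiana Univ. Math. J. 35 (1986).

\bibitem[Br]{Br} S. Brendle, {\em The isoperimetric inequality for a minimal
submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BZ]{BZ} Yu. D. Burago and V. A. Zalgaller, {\em Polyhedral embedding of a
net}, Vestnik Leningrad. Univ. 15 (1960).

\bibitem[BP]{BP} R. Burton and R. Pemantle, {\em Local characteristics, entropy
and limit theorems for spanning trees and domino tilings via
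transfer-impedances}, Ann. Probab. 21 (1993).

\bibitem[Ca]{Ca} T. Carleman, {\em Zur Theorie der Minimalfl\"achen},
Math. Z. 9 (1921).

\bibitem[Ch]{Ch} J. Choe, {\em Isoperimetric inequalities of minimal
submanifolds}, in Global Theory of Minimal Surfaces, Clay Math. Proc. 2 (2005).

\bibitem[CG]{CG} J. Choe and R. Gulliver, {\em Isoperimetric inequalities on
minimal submanifolds of space forms}, Manuscripta Math. 77 (1992).

\bibitem[HX]{HX} Han and Xu, {\em Optimal transport and the ABP method in higher
codimension}, arXiv:2608.27248.

\bibitem[KL]{KL} A. Kassel and T. L\'evy, {\em On the mean projection theorem for
determinantal point processes}, ALEA Lat. Am. J. Probab. Math. Stat. 20 (2023).

\bibitem[Ki]{Ki} G. Kirchhoff, {\em Ueber die Aufl\"osung der Gleichungen, auf
welche man bei der Untersuchung der linearen Vertheilung galvanischer Str\"ome
gef\"uhrt wird}, Ann. Phys. Chem. 72 (1847).

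\bibitem[LSY]{LSY} P. Li, R. Schoen and S.-T. Yau, {\em On the isoperimetric
inequality for minimal surfaces}, Ann. Scuola Norm. Sup. Pisa 11 (1984).

\bibitem[LWZ]{LWZ} Y. Li, Y. Wu and J. Zhou, {\em The sharp isoperimetric
inequality for minimal surfaces in arbitrary codimension}, arXiv:2612.22244.

\bibitem[Ma]{Ma} S. B. Maurer, {\em Matrix generalizations of some theorems on
trees, cycles and cocycles in graphs}, SIAM J. Appl. Math. 30 (1976).

\bibitem[Mx]{Mx} J. C. Maxwell, {\em On reciprocal figures and diagrams of
forces}, Philos. Mag. 27 (1864).

\bibitem[Me]{Me} Y. Memarian, {\em On the maximum number of vertices of critically
embedded graphs}, preprint (2009).

\bibitem[Pe]{Pe} D. Pedoe, {\em An inequality for two triangles},
Proc. Cambridge Philos. Soc. 38 (1942).

\bibitem[PP]{PP} U. Pinkall and K. Polthier, {\em Computing discrete minimal
surfaces and their conjugates}, Experiment. Math. 2 (1993).

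\bibitem[Sa]{Sa} S. Saraf, {\em Acute and nonobtuse triangulations of polyhedral
surfaces}, European J. Combin. 30 (2009).

\bibitem[Se]{Se} D. Serre, {\em Divergence-free positive symmetric tensors and
fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\end{thebibliography}

\end{document}
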